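\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ar}{\mathrm{Ar}}
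\newcommand{\Pet}{\mathrm{Pet}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\trd}{\mathrm{trd}}
\newcommand{\nrd}{\mathrm{nrd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Shimura Curves and the Arithmetic\\ Bogomolov--Miyaoka--Yau Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The purpose of this paper is to determine the Arakelov invariants of Shimura curves of large genus over varying totally real fields. The answer shows that the Bogomolov--Miyaoka--Yau inequality fails for arithmetic surfaces, even smooth ones, by a margin that no change of normalization can absorb.

Let $X$ be a smooth, projective and geometrically connected curve of genus $g\geq2$ over a number field $K$. Assume that $X$ has semistable reduction. Let $\ol\omega_\Ar$ be the relative dualizing sheaf of its minimal regular model, with the Arakelov metric. Let $\delta_v$ be the number of singular points of the geometric fiber at a finite place $v$ of norm $N_v$. For $\sigma:K\to\CC$, let $\delta(X_\sigma)$ be the delta invariant of Faltings \cite{Fal}. Put
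$$
e(X)=\frac{\ol\omega_\Ar^2}{[K:\QQ]},\quad
\delta_f(X)=\frac{\sum_v\delta_v\log N_v}{[K:\QQ]},\quad
\delta_\infty(X)=\frac{\sum_\sigma\delta(X_\sigma)}{[K:\QQ]},\quad
r(K)=\frac{\log|D_K|}{[K:\QQ]},
$$
where $D_K$ is the discriminant, and put $\delta(X)=\delta_f(X)+\delta_\infty(X)$. Let $h_\Fal(X)$ be the Faltings height of the Jacobian for the metric $\|\alpha\|^2=2^{-g}|\int\alpha\wedge\ol\alpha|$. The arithmetic Noether formula \cite{Fal,MB1} reads
\begin{equation}\label{noether}
12\,h_\Fal(X)=e(X)+\delta(X)-4g\log(2\pi).
\end{equation}

For a semistable fibration over a complex curve of genus $g_0$, the inequality $c_1^2\leq3c_2$ takes the form $\omega^2\leq3\delta+(2g-2)(2g_0-2)$. Parshin \cite{Par} asked for an arithmetic analogue. The literal one is
\begin{equation}\label{parshin}
e(X)\leq3\,\delta(X)+(2g-2)\,r(K).
\end{equation}
Bost--Mestre--Moret-Bailly \cite{BMM} disproved it by a computation in genus 2. Such a counterexample can be blamed on normalizations. Indeed, adding a constant multiple of $g$ to the delta invariant, rescaling the metric of $\omega$, or adding a constant to $r(K)$ changes \eqref{parshin} by $O(g)$. The question that does not depend on these choices is whether \eqref{parshin} holds with an extra term $Cg$.

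Modular curves lie on the borderline of this question. For $X_0(N)$ with $N$ squarefree and prime to 6, one has $e\sim3g\log N$ by Abbes--Ullmo \cite{AU} and Michel--Ullmo \cite{MU}, and $\delta\sim g\log N$ by Jorgenson--Kramer \cite{JK}.

Our first theorem answers the question negatively. Each of the two constants in \eqref{parshin} is too small, however much the other one is enlarged.

\begin{thm}\label{BMY}
Let $a,b,C$ be real numbers such that
\begin{equation}\label{abC}
e(X)\leq a\,\delta(X)+b\,(2g-2)\,r(K)+Cg
\end{equation}
for all $X/K$ as above. Then $a>3$ and $b\geq2$. More precisely, the following hold.
\begin{enumerate}[(1)]
\item There are curves $X/K$ of unbounded genus, with good reduction everywhere, such that
$$
e(X)=2\,(2g-2)\,r(K)+O(g),\qquad \delta(X)=O(g),\qquad r(K)=\frac29\log g+O(1).
$$
\item There are semistable curves $X/\QQ$ of unbounded genus such that
$$
e(X)=3\,\delta(X)+4g\log\log g+O(g),\qquad \delta(X)\sim g\log g.
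$$
\end{enumerate}
\end{thm}

In terms of the Chern numbers $c_1^2=e+2(2g-2)r(K)$ and $c_2=\delta+(2g-2)r(K)$, part (1) gives smooth arithmetic surfaces with $c_1^2/c_2\to4$.

Now we describe the curves. Let $F$ be a totally real field of degree $d$. Let $\fd$ and $\fn$ be coprime squarefree ideals of $O_F$. Assume that $d$ plus the number of prime factors of $\fd$ is odd and greater than 1. We also impose throughout the condition
\begin{equation}\label{coprime}
\fd\ \text{ is prime to every prime number $p$ with }\ \QQ(\cos(2\pi/p))\subset F.
\end{equation}
For $F=\QQ$ this says that $\fd$ is prime to 6. Let $\BB$ be the incoherent quaternion algebra over the adeles of $F$ ramified exactly at the real places and at the prime factors of $\fd$. Let $U\subset\BB_f^\times$ be the unit group of an Eichler order of level $\fn$.

The Shimura curve $X_U$ is a connected projective curve over $F$, and its field of constants is the narrow Hilbert class field $K$ of $F$. Denote by $X=X(F,\fd,\fn)$ the same scheme viewed as a geometrically connected curve over $K$. It has semistable reduction, and good reduction outside $\fd\fn$. Write $q$ for the norm of a prime $\fp$ of $F$, and define
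$$
Z(s)=\zeta_F(s)\prod_{\fp|\fd}(1-q^{-s})\prod_{\fp|\fn}(1+q^{-s}).
$$
Theorem \ref{BMY} is deduced from the following formulas.

\begin{thm}\label{main}
For every $d$ there is $c>0$ with the following property. If $X=X(F,\fd,\fn)$ has genus $g\geq2$ and $[F:\QQ]=d$, then
\begin{align*}
\frac{h_\Fal(X)}{g}&=-\frac1{3d}\frac{Z'(-1)}{Z(-1)}-\frac12\log(2\pi^2)+O(g^{-c}),\\
\frac{e(X)}{g}&=-\frac4d\frac{\zeta_F'(-1)}{\zeta_F(-1)}-2+\frac1d\sum_{\fp|\fd}\frac{3q-1}{q-1}\log q+\frac1d\sum_{\fp|\fn}\frac{3q+1}{q+1}\log q+O(g^{-c}),\\
\frac{\delta_f(X)}{g}&=\frac1d\sum_{\fp|\fd}\frac{q+1}{q-1}\log q+\frac1d\sum_{\fp|\fn}\frac{q-1}{q+1}\log q+O(g^{-c}),\\
\frac{\delta_\infty(X)}{g}&=2-2\log(2\pi^4)+O(g^{-c}).
\end{align*}
The implied constants depend only on $d$.
\end{thm}

These formulas also show that the conditions $a>3$ and $b\geq2$ are sharp for Shimura curves. Under these conditions, \eqref{abC} holds for all the curves in Theorem \ref{main}, with $C$ depending only on $a$ and $d$.

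The asymptotic formulas of \cite{AU,MU,JK} concern modular curves, and so does the recent preprint \cite{AIM}. To our knowledge, no such formula was known when the field $F$ varies, and it is the dependence on $F$ that produces the factor 2 in Theorem \ref{BMY}(1). Our main arithmetic inputs are Yuan's formula \cite{Yu1} for the self-intersection of the Hodge bundle with the Petersson metric, and the formula of Yuan--Zhang \cite{YZ} for heights of CM points. What remains is to pass from the Hodge bundle to the dualizing sheaf, and from the Petersson metric to the Arakelov metric, uniformly in $F$.

On the analytic side, the comparison of hyperbolic and Arakelov Green functions goes back to \cite{AU,JK,Kuh}, and limits of determinants of Laplacians in large genus were studied by Naud \cite{Nau}. The preprint \cite{AIM} reports, from a companion paper, that $\delta/g$ converges for Benjamini--Schramm convergent hyperbolic surfaces with systole and spectral gap bounded below. The formula for $\delta$ in Theorem \ref{analytic} is a quantitative form of that statement. It allows variable curvature, which we need because of elliptic points.

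\begin{remark}
The conjectural bounds for $e(X)$ that imply an effective Mordell conjecture \cite{Par,MB2} allow the constant term to depend arbitrarily on $g$. Our results do not contradict them. Theorem \ref{BMY} shows that this term must be $\gg g\log g$ for infinitely many $g$ if $b<2$. We do not know whether \eqref{abC} holds for all curves with some larger absolute constants.
\end{remark}

The paper has three more sections. In \S\ref{sec Shimura}, we carry out the computations at finite places and bound the heights of elliptic points. In \S\ref{sec metric}, we estimate the Arakelov metric and the delta invariant. In \S\ref{sec proof}, we combine these results to prove the two theorems.

\section{Shimura curves and integral models}\label{sec Shimura}

This section contains the arithmetic part of the argument. Put
$$
Q=D_F^{3/2}\,\mathrm N(\fd\fn).
$$
Implied constants depend only on $d$, and on an arbitrarily small $\eps>0$ when it occurs. Only finitely many triples $(F,\fd,\fn)$ of degree $d$ have bounded $Q$, so we may assume in all estimates that $Q$ is large. Arithmetic intersection numbers and heights are divided by the degree of the ground field over $\QQ$.

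\subsection{Shimura curves}

For a real place $\tau$ of $F$, let $B(\tau)$ be the quaternion algebra over $F$ ramified at $\fd$ and at the other real places. With $\CH$ the upper half plane, we have
$$
X_{U,\tau}(\CC)=B(\tau)^\times\backslash\CH^\pm\times\BB_f^\times/U.
$$
Thus for $\sigma:K\to\CC$ above $\tau$, we have $X_\sigma=\Gamma\backslash\CH$. Here $\Gamma=O_+^\times/O_F^\times$ for an Eichler order $O\subset B(\tau)$ of level $\fn$, and the subscript indicates totally positive reduced norm.

For an elliptic point $P\in X(\ol K)$ of order $m_P$, put $a_P=1-1/m_P$. The Hodge bundle of $X$ is $L=\omega_X+\sum_Pa_PP$, and we denote its degree over $K$ by $\chi$. By the volume formula (cf. \cite[\S1.1]{Yu1}),
$$
[K:F]\,\chi=2^{2-d}h_F\,|\zeta_F(-1)|\prod_{\fp|\fd}(q-1)\prod_{\fp|\fn}(q+1),
$$
where $h_F$ is the class number. Since $h_F\leq[K:F]\leq2^dh_F$, the functional equation gives
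\begin{equation}\label{volume}
\chi\asymp D_F^{3/2}\prod_{\fp|\fd}(q-1)\prod_{\fp|\fn}(q+1),\qquad Q^{1-\eps}\ll\chi\ll Q^{1+\eps}.
\end{equation}

Let $\CS$ be the set of isomorphism classes of $O_F$-orders $S$ in totally imaginary quadratic extensions $E/F$ such that $S^\times\neq O_F^\times$. Denote by $h(S)$ the class number of $S$ and by $\eta$ the quadratic character of $E/F$. Let $n$ be the number of prime factors of $\fd\fn$.

\begin{lem}\label{orders}
The set $\CS$ has $O(1)$ elements. For $S\in\CS$, the group $S^\times/O_F^\times$ has order $O(1)$. The conductor of $S$ and the discriminant of $E/F$ have norm $O(1)$ and are prime to $\fd$. Moreover,
$$
2^n\,h(S)\Big(1+\Big|\frac{L'(1,\eta)}{L(1,\eta)}\Big|\Big)\ll h_F\,Q^{1/3+\eps}.
$$
\end{lem}

\begin{proof}
The map $\gamma\mapsto\gamma/\ol\gamma$ embeds $S^\times/O_F^\times$ into the roots of unity of $E$, so this group has order $O(1)$.

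Take $\gamma\in S^\times\setminus O_F^\times$, and let $m>1$ be the order of $\zeta=\gamma/\ol\gamma$. Then $\zeta+\zeta^{-1}\in F$, and
$$
(\gamma\pm\ol\gamma)^2=\gamma\ol\gamma\,(\zeta+\zeta^{-1}\pm2).
$$
After multiplying $\gamma$ by a unit of $F$, the norm $\gamma\ol\gamma$ lies in a fixed set of representatives of $O_F^\times/O_F^{\times2}$. So there are $O(1)$ possibilities for $O_F[\gamma]$. The discriminant of this order is generated by $(\gamma-\ol\gamma)^2$, which divides $m^2$. Also $m$ is prime to $\fd$ by \eqref{coprime}. As $O_F[\gamma]\subset S\subset O_E$, this proves everything except the last estimate.

The class number formula now gives $h(S)\ll h(O_E)\ll h_FD_F^{1/2}L(1,\eta)$. The convexity bound gives $L(1,\eta),\,L'(1,\eta)\ll D_F^\eps$. Finally, $D_F^{1/2}\leq Q^{1/3}$ and $2^n\ll Q^\eps$.
\end{proof}

We use Eichler's formula for optimal embeddings \cite[Chapter 30]{Voi} in two ways. Its local factors are at most 2 at primes dividing $\fd\fn$, and are 1 elsewhere.

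First, the number of points of $X_{U,\tau}(\CC)$ with CM order $S$ is $O(2^nh(S))$. The CM order of an elliptic point belongs to $\CS$, and the $[K:F]$ geometric components of $X_U$ are conjugate. Hence the number $\nu$ of elliptic points of $X$ satisfies
\begin{equation}\label{genus}
\nu\ll Q^{1/3+\eps},\qquad \chi=2g+O(Q^{1/3+\eps}).
\end{equation}

Second, let $R$ be an Eichler order in a totally definite quaternion algebra over $F$, with reduced discriminant dividing $\fd\fn$. Let $R_i$ be the left orders of its right ideal classes. Then
\begin{equation}\label{definite}
\#\{i:R_i^\times\neq O_F^\times\}\ll h_F\,Q^{1/3+\eps},\qquad \#(R_i^\times/O_F^\times)\ll1.
\end{equation}
The second bound holds because $R_i^\times/O_F^\times$ is a finite subgroup of $\mathrm{SO}(3)$ whose elements have order $O(1)$.

\subsection{Integral models}\label{sec model}

Let $\CX$ be the normalization in $X$ of the canonical integral model of $X(F,\fd,O_F)$. It is a scheme over $O_K$. Note that $K/F$ is unramified at all finite places.

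Fix a place $v$ of $K$ above a prime $\fp$ of $F$, and let $W$ be the completed strict henselization of $O_K$ at $v$. Choose a sufficiently small normal subgroup $U'\subset U$ by imposing a principal level structure prime to $\fp\fd\fn$. Let $\CY$ be a connected component of the integral model of $X_{U'}$ over $W$. Then $\CX_W=\CY/G$ for a finite group $G$ acting faithfully on $\CY$, and the generic fiber of $\CY$ has genus $1+|G|\chi/2$. The structure of $\CY$ is as follows.
\begin{enumerate}[(a)]
\item If $\fp\nmid\fd\fn$, then $\CY$ is smooth \cite{Car,Buz}.
\item If $\fp|\fn$, then removing the level at $\fp$ gives a finite map $\pi:\CY\to\CY_0$ of degree $q+1$, \'etale on the generic fiber. Here $\CY_0$ is smooth, and $G$ acts faithfully on it. The scheme $\CY$ is regular. Its special fiber is the union of two smooth curves $C'$ and $C$, crossing transversally at the supersingular points. The map $\pi$ is an isomorphism on $C'$ and is purely inseparable of degree $q$ on $C$. See \cite{Buz,Jar}.
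\item If $\fp|\fd$, then the formal completion of $\CX_W$ is a quotient $\Gamma_\fp\backslash\widehat\Omega_W$ of the formal Drinfeld upper half plane. Here $\Gamma_\fp\subset B^\times/F^\times$ for the totally definite algebra $B$ of discriminant $\fd/\fp$, and $\Gamma_\fp$ acts on the Bruhat--Tits tree without inversions. The completion of $\CY$ is the quotient by a torsion-free normal subgroup. So $\CY$ is regular and semistable, with rational components and a $(q+1)$-regular dual graph. See \cite{BC,Var}.
\end{enumerate}
By \cite[Proposition 10.3.48]{Liu}, the fibers of $\CX$ are reduced and nodal, and they are smooth in case (a). In all cases, the stabilizer of a node of $\CY$ preserves the two branches. If it has order $w$, then the image is a node of thickness $w$.

Let $\ol\CL$ be the pull-back to $\CX$ of the arithmetic Hodge bundle of \cite{Yu1}. It is a hermitian $\QQ$-line bundle extending $L$, with the Petersson metric $\|dz\|_\Pet=2\,\mathrm{Im}(z)$. Its pull-back to $\CY$ is $\omega_\CY$ in cases (a) and (c), and $\pi^*\omega_{\CY_0}$ in case (b). In our normalization, \cite[Theorem 1.1]{Yu1} states that
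\begin{equation}\label{yuan}
\ol\CL^2=\frac{2\chi}{d}\Big(-\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac d2+\sum_{\fp|\fd}\frac{3q-1}{4(q-1)}\log q\Big).
\end{equation}
For $F=\QQ$, this is equivalent to the formula of Kudla--Rapoport--Yang \cite[Theorem 1.0.5]{KRY}, by the Kodaira--Spencer computation of \cite{Yu2}.

Let $\CE$ be the Zariski closure of $\sum_Pa_PP$ in $\CX$. For $v|\fn$, let $C_v$ be the component of the fiber of $\CX$ that is the image of $C$. Define
$$
\ol\CM=(\omega_\CX+\CE,\ \|\cdot\|_\Pet).
$$

\begin{prop}\label{different}
The identity on the generic fiber extends to an isomorphism
$$
\ol\CM\simeq\ol\CL+\sum_{v|\fn}C_v.
$$
Moreover,
$$
\ol\CM^2=\ol\CL^2+\frac{\chi}{2d}\sum_{\fp|\fn}\frac{3q+1}{q+1}\log q.
$$
\end{prop}

\begin{proof}
We first check that no nontrivial element of $G$ acts trivially on a component of the special fiber of $\CY$.

In case (a), this holds because an automorphism of a smooth family of curves of genus at least 2 over $W$ is determined by its reduction \cite[Theorem 1.11]{DM}. In case (b), apply the same fact to $\CY_0$.

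In case (c), we use the uniformization, as in \cite[Lemma 2.1]{Yu2}. Such an element lifts to a nontrivial $\gamma\in\Gamma_\fp$ acting trivially on a component of $\widehat\Omega_W$. Then $\gamma$ has finite order and lies in a conjugate of the kernel of $\mathrm{PGL}_2(O_{F,\fp})\to\mathrm{PGL}_2(\mathbb F_q)$. This kernel is a pro-$p$ group, where $\fp|p$. So $B^\times/F^\times$ contains an element of order $p$. For this element, $\trd^2/\nrd=2+\zeta+\zeta^{-1}$ with $\zeta$ a primitive $p$-th root of unity. This contradicts \eqref{coprime}.

Consequently, $\CY\to\CX_W$ is ramified in codimension one only along the horizontal divisor $\CE$. By the Hurwitz formula, $\omega_\CX+\CE$ pulls back to $\omega_\CY$, and $C_v$ pulls back to $C$. This gives the isomorphism outside $\fn$.

Now assume that $\fp|\fn$. Let $g_0$ be the genus of $\CY_0$, and let $s=C\cdot C'$. Computing the genus on the two fibers of $\CY$ gives
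$$
|G|\chi=(q+1)(2g_0-2)=2(2g_0-2+s),\qquad s=\frac{|G|\chi}{2}\cdot\frac{q-1}{q+1}.
$$
The natural map $\pi^*\omega_{\CY_0}\to\omega_\CY$ is an isomorphism outside $C$, so its divisor is $jC$ for some $j$. Taking degrees on $C'$ gives $2g_0-2+s=2g_0-2+js$. Hence $j=1$, which proves the first assertion.

Finally, on $\CY$ we have
$$
2\,\pi^*\omega_{\CY_0}\cdot C+C^2=2q(2g_0-2)-s=\frac{|G|\chi}{2}\cdot\frac{3q+1}{q+1}.
$$
Divide by $|G|$ and use $\sum_{v|\fp}\log N_v=[K:F]\log q$. This gives the second assertion.
\end{proof}

\subsection{Singular fibers}

The model $\CX$ need not be regular or minimal. The next result bounds the resulting corrections. Denote by $\ol\omega_{\CX,\Ar}$ the dualizing sheaf of $\CX$ with the Arakelov metric.

\begin{prop}\label{nodes}
We have $e(X)=\ol\omega_{\CX,\Ar}^2+O(Q^{1/3+\eps})$ and
$$
\delta_f(X)=\frac{\chi}{2d}\Big(\sum_{\fp|\fd}\frac{q+1}{q-1}\log q+\sum_{\fp|\fn}\frac{q-1}{q+1}\log q\Big)+O(Q^{1/3+\eps}).
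$$
\end{prop}

\begin{proof}
Fix $\fp|\fd\fn$. Put $c_\fp=(q+1)/(q-1)$ if $\fp|\fd$, and $c_\fp=(q-1)/(q+1)$ if $\fp|\fn$. Then $\CY$ has $|G|\chi c_\fp/2$ nodes. For $\fp|\fn$ this was shown above. For $\fp|\fd$ it follows from the Euler characteristic of the $(q+1)$-regular dual graph. So the thicknesses $w_x$ of the nodes $x$ of $\CX_W$ satisfy
$$
\sum_x w_x^{-1}=\chi c_\fp/2.
$$
The minimal resolution of $\CX_W$ has $\sum_xw_x$ nodes and $\sum_x(w_x-1)$ exceptional curves. Its dualizing sheaf is the pull-back of $\omega_\CX$.

Consider together the $[K:F]$ connected components of $\CX\otimes_{O_F}\ol{\mathbb F}_q$. Their nodes correspond to the ideal classes of a totally definite Eichler order of reduced discriminant $\fd\fn$, and the stabilizers are the groups $R_i^\times/O_F^\times$. For $\fp|\fn$, this is the description of the supersingular points \cite[\S11]{Car}. For $\fp|\fd$, it follows from (c). In the latter case, the irreducible components correspond in the same way to two copies of the class set for the reduced discriminant $\fd\fn/\fp$.

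By \eqref{definite}, on average over these connected components, only $O(Q^{1/3+\eps})$ nodes have a nontrivial stabilizer. The same holds for irreducible components if $\fp|\fd$. All $w_x$ are $O(1)$. So on average the resolution has $\chi c_\fp/2+O(Q^{1/3+\eps})$ nodes and $O(Q^{1/3+\eps})$ exceptional curves.

The minimal regular model is obtained by successively contracting rational components that meet the rest of the fiber once. Each contraction removes one node and raises the self-intersection of the dualizing sheaf by $\log N_v$.

We claim that the average number of contractions is $O(Q^{1/3+\eps})$. For $\fp|\fn$, this bounds the total number of components. For $\fp|\fd$, the contracted components form trees in the dual graph, each attached to the rest by one edge. At least half of the vertices of such a tree have valence at most 2. A component with trivial stabilizer has valence $q+1\geq3$. So these vertices are exceptional curves or have a nontrivial stabilizer, and the claim follows.

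Multiply by $d^{-1}\log q$ and sum over $\fp$, noting that $\sum_{\fp|\fd\fn}\log q\leq\log Q$.
\end{proof}

\subsection{Heights of elliptic points}

Let $P_1$ be a point of $X(F,\fd,O_F)$ with CM by the maximal order of $E$. Assume that no prime factor of $\fd$ ramifies in $E$. Then \cite[Theorem 1.7]{YZ} states that
\begin{equation}\label{YZ}
d\cdot h_{\ol\CL}(P_1)=-\frac{L'(0,\eta)}{L(0,\eta)}+\frac12\log\frac{\mathrm N(\fd)}{d_{E/F}}.
\end{equation}
Here $L(s,\eta)$ has no archimedean factors, and $d_{E/F}$ is the norm of the relative discriminant.

\begin{prop}\label{elliptic}
The elliptic points $P\in X(\ol K)$ satisfy
$$
\sum_P\big(1+|h_{\ol\CL}(P)|\big)\ll Q^{1/3+\eps}.
$$
\end{prop}

\begin{proof}
For $\fp\nmid\fd$, consider the two degeneracy maps from $X(F,\fd,\fp)$ to $X(F,\fd,O_F)$. They differ by the Atkin--Lehner automorphism. This automorphism extends to the integral model and preserves $\ol\CM$, since the models $\CY$ are stable. By Proposition \ref{different}, the two pull-backs of $\ol\CL$ differ by a vertical divisor above $\fp$ with multiplicities at most 1 in absolute value. Hence two points related by the Hecke correspondence at $\fp$ have heights differing by at most $\log q$.

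Let $P$ be an elliptic point with CM order $S\in\CS$. Its image in $X(F,\fd,O_F)$ has the same height, and has a CM order containing $S$. By Lemma \ref{orders}, this image is joined to a point $P_1$ with CM by $O_E$ through $O(1)$ Hecke correspondences, at primes of norm $O(1)$ not dividing $\fd$. The same lemma shows that \eqref{YZ} applies to $P_1$. By the functional equation,
$$
h_{\ol\CL}(P)\ll\log Q+\Big|\frac{L'(1,\eta)}{L(1,\eta)}\Big|.
$$
There are $O(2^nh(S))$ such points on all the geometric components of $X_U$ together. Sum over $S$, apply Lemma \ref{orders}, and divide by $[K:F]$.
\end{proof}

\section{Arakelov metrics in large genus}\label{sec metric}

In this section we show that the Arakelov metric of a Shimura curve is close to the Petersson metric on average, and we compute the delta invariant. We state a general theorem in \S\ref{sec heat}, prove it in \S\ref{sec analytic proof}, and check its hypotheses for Shimura curves in \S\ref{sec geometry}.

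\subsection{Almost hyperbolic surfaces}\label{sec heat}

Let $\Sigma$ be a compact Riemann surface of genus $g\geq2$. A conformal metric $\rho|dz|^2$ gives the norm $\|dz\|=\rho^{-1/2}$ on $\omega_\Sigma$. With this convention, the Petersson norm comes from one quarter of the metric of curvature $-1$.

Let $\mu=\frac{i}{2g}\sum_j\alpha_j\wedge\ol\alpha_j$ be the Arakelov probability measure, where the $\alpha_j$ are an orthonormal basis of holomorphic 1-forms. Let $G_\Ar(x,y)$ be the Arakelov Green function. It vanishes to first order on the diagonal, and $\int\log G_\Ar(x,\cdot)\,\mu=0$. The Arakelov metric is the conformal metric with length element $\lim_{y\to x}G_\Ar(x,y)$. The corresponding Chern form of $\omega_\Sigma$ is $(2g-2)\mu$.

Consider a family of such surfaces with smooth conformal metrics $\fm$. Write $dA$ for the area form, $V$ for the total area, $\kappa$ for the curvature, and $\Delta\geq0$ for the Laplace--Beltrami operator. We make three assumptions, with constants uniform in the family.
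\begin{enumerate}[(i)]
\item The injectivity radius is bounded below, and $\kappa$ and each of its covariant derivatives are bounded.
\item The first nonzero eigenvalue of $\Delta$ is at least some $\lambda>0$.
\item There is $\theta>0$ with the following property. Put $R=\theta\log V$, and call $x$ \emph{good} if the ball of radius $R$ around $x$ is isometric to a ball of radius $R$ in $\CH$. Then the points that are not good have total area $O(V^{1-\theta})$.
\end{enumerate}
In this subsection and the next, implied constants and $c>0$ depend only on the constants in (i)--(iii), and $V$ is large. We may assume that $\lambda\leq1/4$ and $\theta<1$.

\begin{thm}\label{analytic}
Write the Arakelov metric as $\frac14e^{2u}\fm$. Then $V=4\pi g+O(V^{1-c})$ and $g\mu\ll dA$. Moreover,
$$
\int_\Sigma|u|\,dA\ll V^{1-c},\qquad
\delta(\Sigma)=\big(2-2\log(2\pi^4)\big)g+O(V^{1-c}).
$$
\end{thm}

Let $p_t(x,y)$ be the heat kernel of $\fm$. Let $k_t(s)$ be the heat kernel of $\CH$ at distance $s$, and put
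$$
b_t(x)=p_t(x,x)-k_t(0).
$$

\begin{lem}\label{heat}
The following estimates hold uniformly in $x$.
\begin{enumerate}[(1)]
\item For $0<t\leq1$, we have $b_t(x)=(\kappa(x)+1)/12\pi+O(t)$.
\item For $t\geq1$, we have $b_t(x)-1/V\ll e^{-\lambda t}$.
\item For $x$ good and $0<t\leq R$, we have $b_t(x)\ll\min(t,1)\,e^{-R/64}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the short-time expansion of the heat kernel, which is uniform by (i). For (2), the spectral expansion gives
$$
0\leq p_t(x,x)-1/V\leq e^{-\lambda(t-1)}p_1(x,x),
$$
and we also have $k_t(0)\ll e^{-t/4}$.

For (3), we use finite propagation speed as in \cite{CGT}. Take an even smooth function $\psi$, with uniformly bounded derivatives, equal to 1 on $[-R/2,R/2]$ and supported in $(-R,R)$. Insert $1=\psi+(1-\psi)$ into
$$
e^{-t\Delta}=\frac1{\sqrt{4\pi t}}\int_\RR e^{-s^2/4t}\cos(s\sqrt\Delta)\,ds.
$$
The kernel of the first term at $(x,x)$ depends only on the ball of radius $R$ around $x$. So it is the same for $\Sigma$ and for $\CH$.

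The second term is $\Phi(\sqrt\Delta)$ for a function $\Phi$. Four integrations by parts give
$$
|\Phi(\xi)|\ll(1+\xi^2)^{-2}e^{-R^2/32t}.
$$
The kernel of $(1+\Delta)^{-2}$ at $(x,x)$ is $\int_0^\infty se^{-s}p_s(x,x)\,ds\ll1$, and likewise on $\CH$. Hence $b_t(x)\ll e^{-R^2/32t}$, which implies (3).
\end{proof}

\subsection{Green functions and determinants}\label{sec analytic proof}

We now prove Theorem \ref{analytic}. The relation $V=4\pi g+O(V^{1-c})$ follows from the Gauss--Bonnet formula, since $\kappa$ is bounded and equals $-1$ at good points. The density of $g\mu$ at $x$ is the supremum of $\|\alpha(x)\|^2$ over holomorphic 1-forms $\alpha$ of $L^2$-norm 1. It is bounded by (i) and the mean value inequality. So $\mu\ll V^{-1}dA$.

\subsubsection*{The Arakelov metric}

Define
$$
\CG(x,y)=\int_0^\infty\Big(p_t(x,y)-\frac1V\Big)dt,\qquad f(x)=\int_\Sigma\CG(x,y)\,\mu(y).
$$
The function $\CG$ is the kernel of the inverse of $\Delta$ on functions of mean zero. The density of $\mu$ has $L^2$-norm $O(V^{-1/2})$. By (ii), so does $f$. Therefore
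\begin{equation}\label{f}
\int_\Sigma|f|\,dA\ll1,\qquad \int_\Sigma f\mu\ll V^{-1}.
\end{equation}
The differential equation and the normalization of $G_\Ar$ give
$$
\log G_\Ar(x,y)=-2\pi\Big(\CG(x,y)-f(x)-f(y)+\int_\Sigma f\mu\Big).
$$
Letting $y\to x$, we obtain
\begin{equation}\label{u}
u=u_0+4\pi f-2\pi\int_\Sigma f\mu,\qquad
u_0(x)=\lim_{y\to x}\Big(-2\pi\CG(x,y)-\log\frac{\dist(x,y)}2\Big).
\end{equation}

On $\CH$, we have $-2\pi\int_0^\infty k_t(s)\,dt=\log\tanh(s/2)$. For $y$ near $x$ and $t\leq1$, the difference $p_t(x,y)-k_t(\dist(x,y))$ is bounded, by the short-time expansion. So dominated convergence gives
$$
u_0(x)=-2\pi\int_0^\infty\Big(b_t(x)-\frac1V\Big)dt.
$$
By Lemma \ref{heat}, this is $O(1)$ everywhere. At a good point, splitting the integral at $t=R$ gives
$$
u_0(x)\ll Re^{-R/64}+R/V+e^{-\lambda R}\ll V^{-c}.
$$
Together with (iii), \eqref{f} and \eqref{u}, this proves $\int|u|\,dA\ll V^{1-c}$.

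The curvature equation reads $(\kappa+\Delta u)\,dA=-2\pi(2g-2)\mu$. It shows that $\Delta u$ is bounded. Hence we also have
\begin{equation}\label{energy}
\int_\Sigma|\nabla u|^2dA=\int_\Sigma u\,\Delta u\,dA\ll V^{1-c}.
\end{equation}

\subsubsection*{The delta invariant}

For a conformal metric $\fm$, put $D(\fm)=\log(\det{}'\Delta/\mathrm{area})$, where $\det'$ is the zeta-regularized determinant. We need three known formulas. In them, $\zeta$ is the Riemann zeta function.

By Wentworth \cite{Wen},
\begin{equation}\label{wentworth}
\delta(\Sigma)=-6D\big(\tfrac14e^{2u}\fm\big)+(1-g)c_0+gc_1,
\end{equation}
where
$$
c_0=-24\zeta'(-1)+1-6\log(2\pi)-2\log2,\qquad c_1=-8\log(2\pi).
$$
Polyakov's formula \cite{OPS} states that
\begin{equation}\label{polyakov}
D(e^{2\phi}\fm)=D(\fm)-\frac1{12\pi}\int_\Sigma\big(|\nabla\phi|^2+2\kappa\phi\big)\,dA.
\end{equation}
Finally, put $\zeta_\CH(s)=\Gamma(s)^{-1}\int_0^\infty k_t(0)\,t^{s-1}dt$. The contribution of the identity to the determinant of a hyperbolic surface \cite{Sar,Nau} is given by
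$$
-4\pi\,\zeta_\CH'(0)=4\zeta'(-1)-\frac12+\log(2\pi).
$$

Let $\zeta_\Sigma$ be the spectral zeta function of $\fm$, and put $B(t)=\int_\Sigma b_t\,dA-1$. Then $\zeta_\Sigma(s)-V\zeta_\CH(s)=\Gamma(s)^{-1}\int_0^\infty B(t)\,t^{s-1}dt$. Therefore
$$
\zeta_\Sigma'(0)-V\zeta_\CH'(0)=-\Gamma'(1)B(0)+\int_0^1\frac{B(t)-B(0)}t\,dt+\int_1^\infty\frac{B(t)}t\,dt.
$$
Lemma \ref{heat} and (iii) give $B(0)\ll V^{1-c}$, and $B(t)-B(0)\ll tV^{1-c}$ for $t\leq1$. They also give $B(t)\ll V^{1-c}$ for $1\leq t\leq R$, and $B(t)\ll Ve^{-\lambda t}$ for $t\geq R$. After decreasing $c$, we conclude that
$$
D(\fm)=\Big(4\zeta'(-1)-\frac12+\log(2\pi)\Big)g+O(V^{1-c}).
$$

Apply \eqref{polyakov} with $\phi=u-\log2$. By \eqref{energy} and the Gauss--Bonnet formula,
$$
D\big(\tfrac14e^{2u}\fm\big)=D(\fm)-\frac23\,g\log2+O(V^{1-c}).
$$
Substitute this into \eqref{wentworth}. The terms with $\zeta'(-1)$ cancel, and the coefficient of $g$ is
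$$
2-8\log(2\pi)+6\log2=2-2\log(2\pi^4).
$$
This completes the proof of Theorem \ref{analytic}.

\subsection{The case of Shimura curves}\label{sec geometry}

Return to $X_\sigma=\Gamma\backslash\CH$, with $\sigma$ above the real place $\tau$. Benjamini--Schramm convergence of congruence surfaces is known \cite{ABB,FR}. We need a rate that is uniform in $F$, and the following lemma provides one.

\begin{lem}\label{margulis}
\begin{enumerate}[(1)]
\item The translation lengths of the hyperbolic elements of $\Gamma$ are $\gg1$. So are the distances between distinct elliptic fixed points in $\CH$.
\item If two hyperbolic elements of $\Gamma$ with different axes both move a point $z$ by at most $\rho$, then $Q\ll e^{(3d-1)\rho}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be hyperbolic with translation length $\ell$, and put $t=\trd(\gamma)^2/\nrd(\gamma)\in O_F$. Then $\tau(t)=4\cosh^2(\ell/2)>4$, while the values of $t$ at the other real places lie in $[0,4]$. Only finitely many algebraic integers of degree at most $d$ satisfy these conditions with $\ell\leq1$. This bounds $\ell$ from below.

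If two elliptic elements have fixed points at distance $s>0$, then their commutator is hyperbolic \cite[\S7.39]{Bea}. It moves each of these points by at most $4s$. This proves (1).

For (2), let $\gamma,\gamma'$ be the two elements. The number $t$ attached to $\gamma$ generates $F$, since its value at $\tau$ differs from all its other values. As $\tau(t)\ll e^\rho$, the discriminant of $t$ gives
$$
D_F\ll e^{2(d-1)\rho}.
$$
Let $\beta\in O$ be the commutator of $\gamma$ and $\gamma'$. These two elements have no common fixed point on $\partial\CH$, because $\Gamma$ is discrete. Hence $y=2-\trd(\beta)=\nrd(\beta-1)$ is nonzero.

For $\fp|\fd\fn$, the quotient of $O_\fp$ by its Jacobson radical is commutative. So $\beta-1$ lies in the radical, and $y\in\fp$. Since $\beta$ moves $z$ by at most $4\rho$, we have $\tau(y)\ll e^{2\rho}$. The values of $y$ at the other real places lie in $[0,4]$. Thus $\mathrm N(\fd\fn)\ll e^{2\rho}$, and (2) follows.
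\end{proof}

Next we smooth the hyperbolic metric at the elliptic points. Let $z$ be the coordinate of the Poincar\'e disc centered at an elliptic fixed point of order $m$. By Lemma \ref{margulis}, there is $r>0$, depending only on $d$, such that the discs $|z|<r$ around the various fixed points are disjoint. Then $w=(z/r)^m$ identifies a neighborhood of the elliptic point of $X_\sigma$ with the unit disc. There the hyperbolic metric is
\begin{equation}\label{cone}
\Big(\frac{2r}m\Big)^2\frac{|w|^{2/m-2}}{(1-r^2|w|^{2/m})^2}\,|dw|^2.
\end{equation}
Fix a smooth nondecreasing function $\varphi:[0,1]\to(0,1]$ that is constant near 0, satisfies $\varphi(s)\geq s$, and equals $s$ for $s\geq1/2$. Replace $|w|$ by $\varphi(|w|)$ in the coefficient of $|dw|^2$ in \eqref{cone}. Doing this at every elliptic point defines a smooth conformal metric $\fm$ on $X_\sigma$.

\begin{prop}\label{hypotheses}
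The surfaces $(X_\sigma,\fm)$ satisfy (i)--(iii), with constants depending only on $d$.
\end{prop}

\begin{proof}
Since $m\ll1$, only finitely many metrics occur on the discs. With Lemma \ref{margulis}(1), this gives (i). It also gives $V=2\pi\chi+O(\nu)$ and $dA\ll dA_{\rm hyp}$, where $dA_{\rm hyp}$ is the hyperbolic area form.

The first nonzero eigenvalue of the orbifold $\Gamma\backslash\CH$ is at least $3/16$, by the Jacquet--Langlands correspondence and the bound of Gelbart--Jacquet; see \cite{Vig}. The Dirichlet integral is conformally invariant. So a smooth function $\phi$ with hyperbolic mean $\phi_0$ satisfies
$$
\int(\phi-\phi_0)^2dA\ll\int(\phi-\phi_0)^2dA_{\rm hyp}\ll\int|\nabla\phi|^2dA.
$$
This gives (ii).

For (iii), put $\rho=(\log Q)/3d$. Let $\alpha$ be the axis of a primitive hyperbolic element of length $\ell$. Let $T_\alpha(s)$ be the set of points moved by at most $s$ by some hyperbolic element with axis $\alpha$. If nonempty, it is the neighborhood of $\alpha$ whose radius $r_s$ satisfies
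$$
\cosh(r_s)\sinh(\ell/2)=\sinh(s/2).
$$
Its area modulo the stabilizer of $\alpha$ is proportional to $\sinh r_s$. For $s\leq\rho$, the displayed relation gives $\sinh r_s/\sinh r_\rho\leq\sinh(s/2)/\sinh(\rho/2)$.

By Lemma \ref{margulis}(2), the sets $T_\alpha(\rho)$ are pairwise disjoint when $Q$ is large. So the points moved by at most $\rho/2$ by a hyperbolic element form a set of area $O(\chi e^{-\rho/4})$ in $\Gamma\backslash\CH$.

A point moved by at most $\rho/2$ by an elliptic element lies within distance $\rho/4+O(1)$ of its fixed point. By \eqref{genus}, all points at such a distance from the elliptic points form a set of area $O(\nu e^{\rho/4})=O(Q^{5/12+\eps})$.

Outside these two sets, the ball of radius $\rho/4$ is embedded and misses the modified discs. In view of \eqref{volume}, this gives (iii).
\end{proof}

\section{Self-intersection numbers}\label{sec proof}

In this section we remove the contribution of the elliptic points and prove the two theorems of the introduction.

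\subsection{The asymptotic formulas}

Let $\ol\omega_\fm$ be the dualizing sheaf of $\CX$, with the norm induced by $\frac14\fm$ at each $\sigma$.

\begin{prop}\label{remove}
We have $\ol\omega_\fm^2=\ol\CM^2+O(Q^{1/3+\eps})$.
\end{prop}

\begin{proof}
Extend the ground field so that all elliptic points are rational. This does not change normalized intersection numbers. The base change of $\CX$ still has nodal fibers, so the closure $\CP$ of an elliptic point $P$ is a $\QQ$-Cartier divisor.

Give $\CP$ the Green function $-\log\|1\|=\log(\varphi(|w|)/|w|)$ on the disc around $P$, extended by zero. Call the resulting arithmetic divisor $\ol\CP$, and put
$$
\ol\CE=\sum_Pa_P\ol\CP,\qquad \ol\CN=\ol\omega_\fm+\ol\CE.
$$
Then $\ol\CN$ and $\ol\CM$ have the same underlying $\QQ$-line bundle. By \eqref{cone}, the logarithm of the ratio of their norms is continuous, uniformly bounded, and supported on the discs. Both curvature measures have total variation $O(1)$ on each disc. Therefore
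$$
\ol\CN^2=\ol\CM^2+O(\nu).
$$
By Proposition \ref{different}, we also have $\ol\CN\cdot\ol\CP=h_{\ol\CL}(P)+O(\log Q)$. So Proposition \ref{elliptic} gives
\begin{equation}\label{NP}
\sum_P\big(1+|\ol\CN\cdot\ol\CP|\big)\ll Q^{1/3+\eps}.
\end{equation}
Since $\ol\omega_\fm^2=\ol\CN^2-2\,\ol\CN\cdot\ol\CE+\ol\CE^2$, it remains to bound $\ol\CE^2$ on both sides.

For the upper bound, put $t=\chi^{-1}\sum_Pa_P\leq\nu/\chi$. Then $\ol\CE-t\ol\CN$ has degree zero on the generic fiber. The Hodge index theorem \cite{Fal,Hri} gives
$$
\ol\CE^2\leq2t\,\ol\CN\cdot\ol\CE-t^2\,\ol\CN^2.
$$
The functional equation of $\zeta_F$ gives
\begin{equation}\label{functional}
-\frac{\zeta_F'(-1)}{\zeta_F(-1)}=\log D_F+O(1).
\end{equation}
So \eqref{yuan} and Proposition \ref{different} show that $\ol\CN^2\ll\chi\log Q$. With \eqref{NP}, we get $\ol\CE^2\leq O(Q^{1/3+\eps})$.

For the lower bound, we use adjunction in the form
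$$
(\ol\omega_\fm+\ol\CP)\cdot\ol\CP\geq-O(1).
$$
To see this, pass to the minimal resolution. There $\CP$ pulls back to its strict transform plus an effective exceptional divisor. So the finite places contribute a nonnegative amount, by the usual adjunction formula for a section. The archimedean contribution is computed on one of finitely many metrized discs, so it is $O(1)$.

For distinct elliptic points we have $\ol\CP\cdot\ol\CP'\geq0$, since their Green functions have disjoint supports. Hence
$$
\ol\CE\cdot\ol\CP\ \geq\ a_P\ol\CP^2\ \geq\ a_P\big(\ol\CE\cdot\ol\CP-\ol\CN\cdot\ol\CP-O(1)\big).
$$
As $1-a_P=1/m_P\gg1$, this implies $\ol\CE\cdot\ol\CP\geq-O(1+|\ol\CN\cdot\ol\CP|)$. Multiply by $a_P$, sum over $P$, and use \eqref{NP}. We get $\ol\CE^2\geq-O(Q^{1/3+\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{hypotheses}, Theorem \ref{analytic} applies to every $(X_\sigma,\fm)$. This gives the formula for $\delta_\infty(X)$.

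The Arakelov norm is $e^{-u}$ times the norm of $\ol\omega_\fm$, and both Chern forms are bounded by a constant times $dA$. Hence
$$
\ol\omega_{\CX,\Ar}^2-\ol\omega_\fm^2
=\frac1{[K:\QQ]}\sum_\sigma\int_{X_\sigma}u\,\big(c_1(\ol\omega_{\CX,\Ar})+c_1(\ol\omega_\fm)\big)\ll g^{1-c}.
$$
By Propositions \ref{nodes} and \ref{remove}, it follows that $e(X)=\ol\CM^2+O(g^{1-c})$. The number $\ol\CM^2$ is given by \eqref{yuan} and Proposition \ref{different}, and $\delta_f(X)$ is given by Proposition \ref{nodes}. In both expressions the coefficient of $\chi$ is $O(\log Q)$. By \eqref{volume} and \eqref{genus}, we may therefore replace $\chi$ by $2g$. This proves the formulas for $e(X)$ and $\delta_f(X)$.

Finally, note that
$$
-\frac{Z'(-1)}{Z(-1)}=-\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\sum_{\fp|\fd}\frac{q\log q}{q-1}+\sum_{\fp|\fn}\frac{q\log q}{q+1}.
$$
Adding the three formulas and using \eqref{noether}, we obtain
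$$
\frac{12\,h_\Fal(X)}g=-\frac4d\frac{Z'(-1)}{Z(-1)}-2\log(2\pi^4)-4\log(2\pi)+O(g^{-c}).
$$
The constant term equals $-6\log(2\pi^2)$, as required.
\end{proof}

\subsection{The counterexamples}

\begin{proof}[Proof of Theorem \ref{BMY}]
For (1), let $F$ run through the totally real cubic fields, and take $\fd=\fn=O_F$. The parity condition and \eqref{coprime} hold, and $X$ has good reduction everywhere. Since $K/F$ is unramified at finite places, $r(K)=\frac13\log D_F$. By \eqref{volume} and \eqref{genus}, we have $g\asymp D_F^{3/2}$. So $r(K)=\frac29\log g+O(1)$. Theorem \ref{main} and \eqref{functional} give $\delta(X)=O(g)$ and
$$
e(X)=\frac43\,g\log D_F+O(g)=2\,(2g-2)\,r(K)+O(g).
$$

For (2), take $F=K=\QQ$ and $\fd=(35)$. Let $\fn$ be generated by the product of the primes $p\leq x$ other than 5 and 7, and let $x\to\infty$. Then $\log g\sim\sum_{p\leq x}\log p\asymp x$. Theorem \ref{main} and Mertens' estimate give $\delta(X)\sim g\log g$ and
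$$
\frac{e(X)-3\,\delta(X)}g=\sum_{p\leq x}\frac{4\log p}{p+1}+O(1)=4\log x+O(1)=4\log\log g+O(1).
$$

If \eqref{abC} holds for all curves, then the first family forces $b\geq2$, and the second forces $a>3$.
\end{proof}

It remains to justify the sharpness statement after Theorem \ref{main}. Let $a>3$. By that theorem and \eqref{functional},
$$
\frac{e(X)-a\,\delta(X)-2(2g-2)\,r(K)}g\leq\frac1d\sum_{\fp|\fn}\frac{3q+1-a(q-1)}{q+1}\log q+O(1),
$$
where the constant now depends on $a$ and $d$. We have omitted the terms with $\fp|\fd$, which are negative. The remaining summands are negative once $q>(a+1)/(a-3)$, and $F$ has at most $d$ primes of any given norm. So the right-hand side is bounded above in terms of $a$ and $d$.

\end{document}
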